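\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\del}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\sF}{\mathscr F}
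\newcommand{\sT}{\mathscr T}
\newcommand{\sU}{\mathscr U}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\bf Optimal stability time for KAM tori\\ in infinite lattices of rotators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a lattice of infinitely many rotators with a weak analytic interaction, we show
that orbits starting at distance $\de$ from almost any Diophantine KAM torus stay
close to it for a time $\exp(c(\log\frac1\de)^{3/2})$. The previously known exponent
was $4/3$. We also show that $3/2$ is optimal, even when the kinetic energy is convex:
for almost every frequency there is an interaction for which, in a time
$\exp(C(\log\frac1\de)^{3/2})$, orbits travel from distance $\de$ to distance one.
Along a sequence $\de\to0$, the same happens for a generic interaction.
\end{abstract}

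\tableofcontents

\section{Introduction}

Once an invariant torus of a Hamiltonian system has been found, one would like to know
how long it traps nearby orbits. With finitely many degrees of freedom, an orbit
starting at distance $\de$ from an analytic Diophantine Lagrangian torus stays at a
comparable distance for a time which is exponential in a power of $1/\de$. In general
one cannot do better than exponential \cite{FF}. For convex nearly integrable systems,
however, Morbidelli and Giorgilli \cite{MG} proved that the time is doubly exponential.
All these estimates deteriorate as the dimension grows. Indeed Bourgain and Kaloshin
\cite{BK} found fast diffusion in quasi-convex systems whose dimension is only
logarithmic in the inverse size of the perturbation.

In infinite dimension, full dimensional tori were constructed by Bourgain \cite{B} for
the NLS equation and, under his Diophantine condition, by Corsi, Gentile and Procesi
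\cite{CGP} for a lattice of rotators; see \cite{DFP,CDZZ} for recent results on long
range interactions. Corsi and Procesi \cite{CP} then proved that the tori of \cite{CGP}
are Lagrangian, and that they are stable for a time
\begin{equation}\label{old}
C_1\exp\Big(C_2\big(\log\tfrac1{\e\de}\big)^{4/3}\Big),
\end{equation}
where $\e$ is the size of the interaction. To our knowledge this is the best bound
available for these tori, and no upper bound on their stability time is known.

In this paper we determine the correct exponent, which is $3/2$. In the setting of
\cite{CP} we prove stability for a time $\exp(c(\log\frac1\de)^{3/2})$ for almost every
torus, and the same bound with a $\log\log$ correction for every Diophantine torus; see
Theorem \ref{stab}. We then prove a matching upper bound for the standard kinetic energy
$\frac12\sum_jI_j^2$; see Theorem \ref{instab}. Thus convexity does not improve the
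exponent, and the theorem of \cite{MG} has no analogue in this setting.

The lower bound is obtained in two steps. We first straighten the torus with the
coordinates of \cite{CP}, which extend those of \cite{BB}. Then, in place of an
iterated Birkhoff normal form, we solve a Hamilton--Jacobi equation truncated at Fourier
order $K$ by a single contraction. This costs no analyticity, so the remainder has the
size of the Fourier tail. The stability time is then read off directly from the smallest
divisor of order at most $K$, as in the finite dimensional result of \cite{Bou}.

The upper bound is the main part of the work. Let $m$ be of order $\log\frac1\de$. Signed
sums of $m$ typical frequencies approximate every sufficiently small number to within
$e^{-cm}$; this is a variant of Lueker's theorem on random subset sums \cite{L}. It gives
about $m^{3/2}$ independent resonances, each of order $m^{3/2}$, which all pass within
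$\de$ of the torus. We link the corresponding resonant angles into \emph{gear trains},
in which each angle turns twice as fast as the next. The last angle of a train behaves
like a rotator with an exponentially large moment of inertia: it is slow even when it
carries much energy. An exponentially weak pendulum can therefore transfer energy between
two such rotators without being averaged out.

We make the gear constraints exactly invariant by building the reaction forces into the
potential, in the spirit of Tao's embeddings of flows into potential wells \cite{T}. The
reduced system is a version of Arnold's example \cite{A}. We treat it variationally, as
was first done by Bessi \cite{Be}, following the scheme of broken Jacobi geodesics used by
Kaloshin, Levi and Saprykina \cite{KLS}.

The count of the degrees of freedom in our construction agrees with \cite{BK}, but here
the orbit has to start near a prescribed Diophantine torus, and one interaction has to
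work at all scales. Diffusion in lattices of pendula is proved in \cite{KLS,GG}; those
works do not concern the neighbourhood of full dimensional tori. For the NLS equation,
subexponential stability of the origin is proved in \cite{FG,BMP}, and polynomial
stability of Bourgain's tori in \cite{CLSY}.

\section{Setting and main results}

We work in the framework of \cite{CP}. Fix $q>1$ and $s>0$, put $\jap j=\max\{1,|j|\}$,
and let $\ell^\infty_q$ be the space of real sequences with
$\|I\|_q:=\sup_{j\in\Z}\jap j^q|I_j|<\infty$. The phase space is
$\T^\Z\times\ell^\infty_q$, with $\T=\R/2\pi\Z$. The torus $\T^\Z$ carries the distance
induced by $\ell^\infty$, and the product carries the maximum of the two distances. We
write $a\cdot b=\sum_ja_jb_j$, and $|\cdot|$ is the Euclidean norm. For $\nu$ in the set
$\Z^\Z_f$ of finitely supported integer sequences, let
\[
|\nu|_\star:=\sum_{j\in\Z}\sqrt{\jap j}\,|\nu_j| .
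\]

\begin{defi}
For a Banach space $V$, we denote by $\cA_s(V)$ the space of maps $F:\T^\Z\to V$ with
\[
F(\f)=\sum_{\nu\in\Z^\Z_f}F_\nu e^{\ii\nu\cdot\f},\qquad
\nn F_s:=\sum_{\nu\in\Z^\Z_f}\|F_\nu\|_V\,e^{s|\nu|_\star}<\infty ,
\]
the coefficients being taken in the complex version of $V$. We denote by $\sF$ the closed
unit ball of $\cA_{4s}(\R)$.
\end{defi}

We study the Hamiltonian
\begin{equation}\label{ham}
H(\theta,I)=\om_0\cdot I+\tfrac12\,I\cdot QI+\e f(\theta)
\end{equation}
under the following hypotheses.
\begin{itemize}
\item $\om_0\in\ell^\infty$.
\item $Q$ is a real symmetric invertible matrix, and the matrices $(|Q_{ij}|)$ and
$(|(Q^{-1})_{ij}|)$ are bounded on $\ell^\infty$ and on $\ell^\infty_q$.
\item $f\in\sF$. (The bound on the norm is just a normalization of $\e$.)
\end{itemize}
The equations of motion are $\dot\theta=\om_0+QI$, $\dot I=-\e\,\del_\theta f(\theta)$.
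By \eqref{basic} below the vector field is globally Lipschitz, so the flow is complete.

We give $\cB:=\{\|I\|_q\le\frac12\}=\prod_j[-\frac12\jap j^{-q},\frac12\jap j^{-q}]$ the
product of the uniform probability measures; ``almost every'' refers to this measure. For
$I_0\in\cB$ we write $\om=\om(I_0):=\om_0+QI_0$. Fix a small $\gamma\in(0,1)$ and let
\[
\cC:=\Big\{I_0\in\cB:\ |\om\cdot\nu|\ge\gamma\prod_{j\in\Z}(1+\jap j^2\nu_j^2)^{-(q+1)}
\quad\text{for all }\nu\in\Z^\Z_f\setminus\{0\}\Big\}.
\]

\begin{theorem}[\cite{CGP}, in the form stated in {\cite[Section 2]{CP}}]\label{kam}
The set $\cC$ has positive measure, and there are $\e_0,C_0>0$ with the following
property. For $f\in\sF$, $|\e|<\e_0$ and $I_0\in\cC$ there exist
$\al\in\cA_{3s/2}(\ell^\infty)$ and $A\in\cA_{3s/2}(\ell^\infty_q)$ such that
\begin{gather}
\om\cdot\del_\f\al=QA,\qquad
\om\cdot\del_\f A=-\e\,\del_\theta f(\f+\al(\f)),\label{inv}\\
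\nn\al_{3s/2}+\nn A_{3s/2}\le C_0|\e| .\label{small}
\end{gather}
In particular $\sT:=\{(\f+\al(\f),I_0+A(\f)):\f\in\T^\Z\}$ is an invariant torus with
frequency $\om$.
\end{theorem}

We have applied the statement in \cite{CP} with $3s/4$ in place of $s$, so that its
assumption on $\del_\theta f$ follows from $f\in\sF$. We use nothing about $\sT$ except
\eqref{inv} and \eqref{small}, and our results hold for any torus with these two
properties. We decrease $\e_0\le1$ when needed, depending only on $q,s,C_0$.

\begin{defi}
Let $\sU_\de$ be the set of points at distance less than $\de$ from $\sT$. The
\emph{stability time} $T(\de)$ is the supremum of the $T\ge0$ such that every orbit
starting in $\sU_{\de/2}$ stays in $\sU_\de$ for $|t|\le T$.
\end{defi}

The following two theorems are our main results.

\begin{theorem}[Stability]\label{stab}
There are an absolute constant $\kappa_1>0$ and a constant $c=c(q)>0$ such that the
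following holds for all $f\in\sF$ and $0<|\e|<\e_0$.
\begin{enumerate}
\item[(i)] For every $I_0\in\cC$ and all $\de<\de_0$,
\[
T(\de)\ge\frac1{|\e|}\exp\bigg(c\,s\Big(\frac{\log(1/\de)}{\log\log(1/\de)}\Big)^{3/2}\bigg).
\]
\item[(ii)] For almost every $I_0\in\cC$ and all $\de<\de_1(I_0)$,
\[
T(\de)\ge\frac1{|\e|}\exp\Big(\kappa_1s\,\big(\log(1/\de)\big)^{3/2}\Big).
\]
\end{enumerate}
The positive thresholds $\de_0,\de_1(I_0)$ and the exceptional null set do not depend on
$\e$ or $f$.
\end{theorem}

\begin{theorem}[Instability]\label{instab}
There is an absolute constant $\kappa_2$ such that the following holds. Let $Q=\Id$ and
$\om_0\in\ell^\infty$. For almost every $I_0\in\cC$ there exist $f_*\in\sF$ and a dense
$G_\delta$ set $\mathscr G\subset\sF$ such that, for every $\e\in(0,\e_0)$:
\begin{enumerate}
\item[(i)] if $f=f_*$, then for every sufficiently small $\de$ some orbit starts in
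$\sU_\de$ and lies outside $\sU_1$ at a time
\[
0<t\le\exp\Big(\kappa_2s\,\big(\log(1/\de)\big)^{3/2}\Big);
\]
\item[(ii)] if $f\in\mathscr G$, the same holds along a sequence $\de\to0$.
\end{enumerate}
In both cases $\sT$ is Lyapunov unstable.
\end{theorem}

For $f=f_*$ the two theorems together give
\[
\kappa_1s\le\liminf_{\de\to0}\frac{\log T(\de)}{(\log(1/\de))^{3/2}}
\le\limsup_{\de\to0}\frac{\log T(\de)}{(\log(1/\de))^{3/2}}\le\kappa_2s .
\]
So both the exponent and the linear dependence on the analyticity width are optimal. The
bound \eqref{old} is proved in \cite{CP} for $\de\le C\sqrt\e$, where
$\log\frac1{\e\de}\le3\log\frac1\de+O(1)$. Hence for small $\de$ Theorem \ref{stab}(i)
improves it for every torus considered there.

Theorem \ref{stab} comes from an estimate which requires only that $\om$ be
non-resonant. For $K\ge1$ set
\[
\Gamma(K):=\max\Big\{1,\ \max_{0<|\nu|_\star\le K}|\om\cdot\nu|^{-1}\Big\}.
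\]

\begin{theorem}\label{general}
There is $c_*=c_*(q,s,Q,C_0)>0$ such that, if $K\ge1$ and $\de K^{2q}\Gamma(K)\le c_*$,
then $T(\de)\ge|\e|^{-1}e^{sK}$.
\end{theorem}

Theorem \ref{instab} comes from a finite dimensional construction. From now on $m$ is a
power of $4$, so that the sets
\[
\Lambda_m:=\{j\in\Z:\ m\le j<4m\}\cup\{j\in\Z:\ m^2\le-j<4m^2\}
\]
are pairwise disjoint.

\begin{theorem}\label{block}
Let $Q=\Id$. For almost every $I_0\in\cB$ and all large $m$ there is a real trigonometric
polynomial $f_m$ in the angles $(\theta_j)_{j\in\Lambda_m}$, with
$\nn{f_m}_{4s}\le e^{-sm^{3/2}}$, such that the following holds. For every
$\e\in[1/m,1]$ the equation $\ddot\theta=-\e\,\del_\theta f_m(\theta)$ on
$\T^{\Lambda_m}$ has a solution with
\[
\|\dot\theta(0)-\om\|_q\le e^{-m/5},\qquad
\|\dot\theta(t_m)-\om\|_q\ge\sqrt m\quad\text{for some }\ 0<t_m\le e^{350sm^{3/2}} .
\]
Here $\om$ and the norms are restricted to $\Lambda_m$.
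\end{theorem}

\begin{rmk}
In Theorem \ref{instab} both $f_*$ and $\mathscr G$ depend on $I_0$; we do not claim
that a single interaction destabilizes almost all tori. We also leave open whether the
$\log\log$ in Theorem \ref{stab}(i) is needed on the null set excluded from (ii).
\end{rmk}

\section{Preliminary bounds}

Unless otherwise stated, $C$ denotes constants which may depend on $q,s,Q,\gamma,C_0$,
but not on $\e,f,\de,K,m$. For $a\in\ell^\infty$, $b\in\ell^\infty_q$ and
$\nu\in\Z^\Z_f$ one has
\begin{equation}\label{basic}
|a\cdot b|\le C\|a\|_\infty\|b\|_q,\qquad
|\nu\cdot a|\le|\nu|_\star\|a\|_\infty,\qquad
\|\nu\|_q\le|\nu|_\star^{2q}.
\end{equation}
The first bound uses $q>1$. The last one holds because
$\jap j^q|\nu_j|\le(\sqrt{\jap j}\,|\nu_j|)^{2q}$ for integer $\nu_j$. By the second,
elements of $\cA_s(V)$ are smooth and can be differentiated term by term. Also, a bounded
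bilinear map $V\times V'\to V''$ induces one $\cA_s(V)\times\cA_s(V')\to\cA_s(V'')$.

\begin{lemma}\label{count}
Let $\cN(K)$ be the number of $\nu\in\Z^\Z_f$ with $|\nu|_\star\le K$. There are an
absolute constant $\kappa_0$ and a constant $C_q$, depending only on $q$, such that for
$K\ge1$ and $I_0\in\cC$
\[
\cN(K)\le e^{\kappa_0K^{2/3}},\qquad
\Gamma(K)\le\gamma^{-1}e^{C_qK^{2/3}\log(1+K)} .
\]
\end{lemma}

\begin{proof}
For $\beta>0$ we have $\sum_\nu e^{-\beta|\nu|_\star}=\prod_j\coth(\beta\sqrt{\jap j}/2)$.
Hence
\[
\log\cN(K)\le\beta K+3\int_0^\infty\log\coth(\beta\sqrt x/2)\,dx
=\beta K+\frac3{\beta^2}\int_0^\infty\log\coth(\sqrt x/2)\,dx ,
\]
and we take $\beta=K^{-1/3}$. If $|\nu|_\star\le K$ and $\nu$ has $d$ non-zero entries,
then $2^d\le\cN(K)$, so $d\le2\kappa_0K^{2/3}$. Each of these entries satisfies
$1+\jap j^2\nu_j^2\le1+K^4$, which gives the second bound.
\end{proof}

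For typical frequencies the logarithm can be removed, and moreover the numbers
$\om\cdot\nu$ fill a small interval very densely. The next two lemmas are proved in
Appendix \ref{measure}.

\begin{lemma}\label{typical}
For almost every $I_0\in\cB$ one has $\Gamma(K)\le e^{2\kappa_0K^{2/3}}$ for all large
integers $K$.
\end{lemma}

\begin{lemma}\label{subset}
Let $Q=\Id$, $\tau:=\frac14(4m)^{-q}$ and $B_i:=\{j:(i+1)m\le j<(i+2)m\}$ for $i=0,1,2$.
For almost every $I_0\in\cB$ and all large $m$ the following holds. For each $i$ and each
$t\in[-\tau,\tau]$ there is $\nu\in\{-1,0,1\}^{B_i}$ with $|\om\cdot\nu-t|\le e^{-m/4}$.
\end{lemma}

Set $\Theta(\f):=\f+\al(\f)$ and $M:=d\Theta=\Id+d\al$. Let $M^T$ be the transpose of $M$
with respect to the pairing of $\ell^\infty$ with $\ell^\infty_q$.

\begin{lemma}\label{operators}
$M(\f)$ is invertible on $\ell^\infty$, and $M^T(\f)$ has an inverse $N(\f)$ on
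$\ell^\infty_q$. In the corresponding operator norms,
\[
\nn{M-\Id}_s+\nn{M^T-\Id}_s+\nn{N-\Id}_s+\nn{dA}_s\le C|\e| ,
\]
where $dA$ acts from $\ell^\infty$ to $\ell^\infty_q$. Moreover
$a\cdot Nb=M^{-1}a\cdot b$ for $a\in\ell^\infty$, $b\in\ell^\infty_q$.
\end{lemma}

\begin{proof}
The $\nu$-th Fourier coefficients of $M-\Id$, $M^T-\Id$ and $dA$ are the rank one operators
\[
a\mapsto\ii(\nu\cdot a)\al_\nu,\qquad b\mapsto\ii(\al_\nu\cdot b)\nu,\qquad
a\mapsto\ii(\nu\cdot a)A_\nu .
\]
By \eqref{basic} their norms are at most
$C|\nu|_\star^{2q}(\|\al_\nu\|_\infty+\|A_\nu\|_q)$. Since
$|\nu|_\star^{2q}\le Ce^{s|\nu|_\star/2}$, the three bounds follow from \eqref{small}.
The inverses are given by Neumann series. Finally
$a\cdot Nb=M^{-1}a\cdot M^TNb=M^{-1}a\cdot b$.
\end{proof}

\section{Coordinates adapted to the torus}

The coordinates of this section and the isotropy of $\sT$ are taken from \cite{CP}. We
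include direct proofs of the facts we need.

As $\al$ is $C|\e|$-Lipschitz, $\Theta$ is a diffeomorphism of $\T^\Z$ with a
$2$-Lipschitz inverse. We may therefore define global coordinates
$(\f,y)\in\T^\Z\times\ell^\infty_q$ by
\begin{equation}\label{coord}
\theta=\Theta(\f),\qquad I=I_0+A(\f)+N(\f)y .
\end{equation}

\begin{lemma}\label{distance}
If $d$ is the distance of $(\theta,I)$ from $\sT$, then
$\frac9{10}d\le\|y\|_q\le\frac{11}{10}d$.
\end{lemma}

\begin{proof}
Clearly $d\le\|Ny\|_q$. Suppose that $(\theta,I)$ is at distance $d'$ from the point of
$\sT$ with parameter $\f'$. Then $\dist(\f,\f')\le2d'$, so that
$\|Ny\|_q\le d'+\|A(\f)-A(\f')\|_q\le(1+C|\e|)d'$. Take the infimum over $\f'$ and use
Lemma \ref{operators}.
\end{proof}

\begin{lemma}\label{isotropy}
For all $a,a'\in\ell^\infty$ one has $dA[a]\cdot Ma'=dA[a']\cdot Ma$ on $\T^\Z$.
\end{lemma}

\begin{proof}
Let $W\in\cA_s(\R)$ be the difference of the two sides. Differentiating \eqref{inv} gives
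\[
\om\cdot\del_\f\big(dA[a]\cdot Ma'\big)=-\e\,d^2f(\Theta)[Ma,Ma']+dA[a]\cdot Q\,dA[a'],
\]
which is symmetric in $a,a'$. Thus $\om\cdot\del_\f W=0$, and $W$ is constant since $\om$
is non-resonant. The mean of $dA[a]\cdot Ma'$ is
$\sum_\nu(\nu\cdot a)(\nu\cdot a')A_\nu\cdot\al_{-\nu}$, which is also symmetric. Hence
$W=0$.
\end{proof}

\begin{lemma}\label{equations}
Let $\cH(\f,y):=\om\cdot y+\frac12N(\f)y\cdot QN(\f)y$. Along every orbit of \eqref{ham},
\[
\dot\f\cdot b=\del_y\cH[b]\quad(b\in\ell^\infty_q),\qquad
\dot y_j=-\del_{\f_j}\cH\quad(j\in\Z).
\]
\end{lemma}

\begin{proof}
Write $z=Ny$, $w=M^{-1}Qz$ and $\del_j=\del_{\f_j}$. By \eqref{inv}, $M\om=\om+QA$.
Therefore $M\dot\f=\dot\theta=M\om+Qz$, that is $\dot\f=\om+w$. This is the first
identity, because $\del_y\cH[b]=\om\cdot b+Qz\cdot Nb=(\om+w)\cdot b$.

Again by \eqref{inv}, $\dot I=dA[\om]$, so $\dot z=-dA[w]$. Also
$(\del_jM)\om=Q\,\del_jA$. Differentiating $y_j=Me_j\cdot z$, where $e_j$ is the $j$-th
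coordinate vector, we get
\[
\dot y_j=Q\,\del_jA\cdot z+(\del_jM)w\cdot z-Me_j\cdot dA[w].
\]
The first term equals $dA[e_j]\cdot Mw$, and so cancels the third by Lemma
\ref{isotropy}. On the other hand $\del_jN=-N(\del_jM^T)N$, whence
$\del_j\cH=-Qz\cdot N(\del_jM^T)z=-(\del_jM)w\cdot z$.
\end{proof}

\section{The truncated Hamilton--Jacobi equation}

We look for a family of Lagrangian graphs $y=\eta+Y(\f,\eta)$ on each of which $\cH$ is
almost constant. The parameter $\eta$ will then be almost conserved.

\begin{lemma}\label{HJ}
Let $K\ge1$ and $\de K^{2q}\Gamma(K)\le c_*$, with $c_*$ small enough. There is a $C^1$
map $Y:\T^\Z\times\{\|\eta\|_q<\de\}\to\ell^\infty_q$, depending on finitely many angles,
such that
\begin{equation}\label{Ybounds}
\|Y\|_q\le\de/20,\qquad\|\del_\eta Y\|\le1/2,\qquad\del_{\f_j}Y_i=\del_{\f_i}Y_j ,
\end{equation}
and such that $\widetilde\cH(\f,\eta):=\cH(\f,\eta+Y(\f,\eta))$ satisfies
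\begin{equation}\label{remainder}
\|\del_\f\widetilde\cH\|_q\le C|\e|\,\de^2K^{2q}e^{-sK}.
\end{equation}
The constant $C$ does not depend on $c_*$.
\end{lemma}

\begin{proof}
For $Y,Y'\in\cA_s(\ell^\infty_q)$ let $b(Y,Y'):=\frac12NY\cdot QNY'\in\cA_s(\R)$. By
Lemma \ref{operators} there is $C_1$ such that
\[
\nn{b(Y,Y')}_s\le C_1\nn Y_s\nn{Y'}_s,\qquad
\nn{b(\eta,\eta)-\tfrac12\eta\cdot Q\eta}_s\le C_1|\e|\,\|\eta\|_q^2
\]
for constant $\eta$. Define $\mathcal R:\cA_s(\R)\to\cA_s(\ell^\infty_q)$ by
\[
\mathcal RE:=\sum_{0<|\nu|_\star\le K}\frac\nu{\om\cdot\nu}\,E_\nu e^{\ii\nu\cdot\f}.
\]
This operator vanishes on constants, and by \eqref{basic} its norm is at most
$K^{2q}\Gamma(K)\le c_*/\de$. Consider
\[
\Psi(Y,\eta):=-\mathcal R\,b(\eta+Y,\eta+Y),\qquad\nn Y_s\le\de/20,\quad\|\eta\|_q<\de .
\]
Assume $4C_1c_*\le1/40$. Then $\nn\Psi_s\le\de/40$, and both partial differentials of
$\Psi$ have norm at most $1/40$. So $\Psi(\cdot,\eta)$ has a unique fixed point $Y$, which
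is $C^1$ in $\eta$ and satisfies the first two bounds in \eqref{Ybounds}. Being in the
range of $\mathcal R$, it is the gradient in $\f$ of a trigonometric polynomial of order
at most $K$. This gives the symmetry in \eqref{Ybounds} and the joint regularity.

Furthermore $\nn Y_s\le2\nn{\Psi(0,\eta)}_s\le2C_1c_*|\e|\de\le|\e|\de$. Hence
$E:=b(\eta+Y,\eta+Y)$ satisfies
\[
\nn{E-\tfrac12\eta\cdot Q\eta}_s\le4C_1|\e|\de^2 .
\]
Since $\om\cdot Y=-\sum_{0<|\nu|_\star\le K}E_\nu e^{\ii\nu\cdot\f}$, we have
\[
\widetilde\cH=\om\cdot\eta+\om\cdot Y+E
=\om\cdot\eta+E_0+\sum_{|\nu|_\star>K}E_\nu e^{\ii\nu\cdot\f}.
\]
Now \eqref{remainder} follows from \eqref{basic} and from
$\sup_{x\ge K}x^{2q}e^{-sx}\le CK^{2q}e^{-sK}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
If $\|y\|_q<0.9\,\de$, the map $\eta\mapsto y-Y(\f,\eta)$ is a contraction of the closed
ball of radius $0.95\,\de$. So the equation $y=\eta+Y(\f,\eta)$ defines a $C^1$ function
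$\eta(\f,y)$. Along an orbit in this region,
\[
\dot y=d_\f Y[\dot\f]+(\Id+\del_\eta Y)\dot\eta .
\]
By Lemma \ref{equations} and the symmetry in \eqref{Ybounds},
\[
\del_{\f_j}\widetilde\cH=-\dot y_j+\dot\f\cdot\del_{\f_j}Y=-\dot y_j+(d_\f Y[\dot\f])_j .
\]
Therefore $(\Id+\del_\eta Y)\dot\eta=-\del_\f\widetilde\cH$. Using \eqref{remainder} and
$\de K^{2q}\le c_*$ we obtain, for $c_*$ small,
\[
\|\dot\eta\|_q\le2Cc_*|\e|\,\de\,e^{-sK}\le\tfrac1{10}|\e|\,\de\,e^{-sK}.
\]
An orbit starting in $\sU_{\de/2}$ has $\|y(0)\|_q<0.55\,\de$ by Lemma \ref{distance}.
As long as $\|y\|_q\le0.8\,\de$ and $|t|\le|\e|^{-1}e^{sK}$, we get
\[
\|y(t)\|_q\le\|y(0)\|_q+2\cdot\frac\de{20}+\|\eta(t)-\eta(0)\|_q<0.75\,\de .
\]
By continuity this bound holds for all $|t|\le|\e|^{-1}e^{sK}$. By Lemma \ref{distance}
the orbit stays in $\sU_\de$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $L=\log(1/\de)$. For (i) take $K=c(L/\log L)^{3/2}$. If $c=c(q)$ is small, Lemma
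\ref{count} gives $\Gamma(K)\le\gamma^{-1}\de^{-1/2}$ for small $\de$. For (ii) take
$K=\lfloor(L/4\kappa_0)^{3/2}\rfloor$, so that $\Gamma(K)\le\de^{-1/2}$ for small $\de$ by
Lemma \ref{typical}. In both cases $\de K^{2q}\Gamma(K)\to0$ as $\de\to0$, and Theorem
\ref{general} applies. One can take $\kappa_1=\frac12(4\kappa_0)^{-3/2}$.
\end{proof}

\section{A pendulum and two heavy rotators}

We now turn to instability, starting with the model that will be embedded in the lattice.
In this section all constants are absolute. Given $R_1,R_2>0$, consider the system for
$(\chi,\xi)\in\R\times\R^2$
\begin{equation}\label{model}
\chi''=g(\xi)\sin\chi,\qquad\xi''=(1-\cos\chi)\nabla g(\xi),\qquad
g(\xi):=3-\cos\frac{\xi_1}{R_1}-\cos\frac{\xi_2}{R_2}.
\end{equation}
Note that $1\le g\le5$. If the angles $\xi_i/R_i$ are slow, the velocity $\xi'$ can be
turned into any direction in polynomial time.

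\begin{lemma}\label{drift}
There are $\sigma\in(0,1)$ and $C>0$ such that the following holds. Let
$R=\max\{R_1,R_2\}$, let $1\le v\le\sigma\min\{R_1,R_2\}$, and let $V^\pm\in\R^2$ satisfy
$|V^\pm|=v$. Then \eqref{model} has a solution such that, for some $0<T\le CR^4$,
\[
|\chi'(0)|\le8,\qquad|\xi'(0)-V^-|\le8,\qquad|\xi'(T)-V^+|\le8 .
\]
\end{lemma}

We work on the energy level
\begin{equation}\label{energy}
\chi'^2+|\xi'|^2=v^2+2(1-\cos\chi)g(\xi).
\end{equation}
By Maupertuis' principle, the solutions on this level are the geodesics of the complete
metric $(v^2+2(1-\cos\chi)g)(d\chi^2+|d\xi|^2)$ on $\R^3$, parametrized according to
\eqref{energy}. For $X\ne X'$ in $\R^2$, let $\rho(X,X')$ be the distance from $(\pi,X)$
to $(3\pi,X')$ in this metric. For a path joining these points in any time $T$, set
\[
\cE:=\int_0^T\Big(\tfrac12\chi'^2+(1-\cos\chi)g(\xi)+\tfrac12|\xi'-V|^2\Big)dt,\qquad
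V:=v\,\frac{X'-X}{|X'-X|}.
\]
Since $ab\le\frac12(a^2+b^2)$ and $\int\xi'\cdot V\,dt=v|X'-X|$, the length of the path
is at most $v|X'-X|+\cE$, with equality when \eqref{energy} holds.

\begin{lemma}\label{segment}
Let $\sigma$ be small enough, $1\le v\le\sigma\min\{R_1,R_2\}$ and $|X'-X|\ge vR^2$. Then
\begin{equation}\label{length}
\Big|\rho(X,X')-v|X'-X|-4\sqrt{g(X)}-4\sqrt{g(X')}\Big|\le1 .
\end{equation}
Every minimizing geodesic, parametrized according to \eqref{energy}, has $\cE\le19$, has
duration between $1$ and $\rho(X,X')/v^2$, and has $\chi'>0$ at both ends.
\end{lemma}

\begin{proof}
We fix first a large constant $T_0$, and then $\sigma$ small in terms of $T_0$. All the
paths below have $|\xi'|\le5v$; for geodesics this follows from \eqref{energy}. Hence
along them $|\frac d{dt}g(\xi)|\le8\sigma$, and their duration is at least
$R^2/5\ge\sigma^{-2}/5\ge2T_0+2$.

For the upper bound take $T=|X'-X|/v$ and $\xi=X+tV$. Let
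\[
\chi=4\arctan e^{t\sqrt{g(X)}}\ \text{ on }[0,T_0],\qquad
\chi=2\pi+4\arctan e^{(t-T)\sqrt{g(X')}}\ \text{ on }[T-T_0,T],
\]
let $\chi=2\pi$ on $[T_0+1,T-T_0-1]$, and interpolate linearly on the two remaining
intervals. For constant $g$, half a separatrix contributes
$\int_\pi^{2\pi}2\sqrt g\sin(\chi/2)\,d\chi=4\sqrt g$ to $\cE$. So this path has
\[
\cE\le4\sqrt{g(X)}+4\sqrt{g(X')}+C\sigma T_0^2+Ce^{-2T_0}.
\]
This proves the upper bound in \eqref{length}. It follows that a minimizing geodesic has
$\cE\le8\sqrt5+1\le19$.

For such a geodesic $\int(1-\cos\chi)\,dt\le19$. So at some time $t_*\le T_0$ we have
$1-\cos\chi\le19/T_0$, and thus $|\cos(\chi(t_*)/2)|\ge1-10/T_0$. Since
\[
\tfrac12\chi'^2+(1-\cos\chi)g\ge4\sqrt g\,\Big|\frac d{dt}\cos\frac\chi2\Big|
\]
and $\cos(\chi(0)/2)=0$, the interval $[0,t_*]$ contributes to $\cE$ at least
\[
4\big(\sqrt{g(X)}-4\sigma T_0\big)(1-10/T_0)\ge4\sqrt{g(X)}-\tfrac12 .
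\]
The same argument applies at the other end, on a disjoint time interval. This proves
\eqref{length}. The upper bound on the duration holds because, under \eqref{energy}, the
length element is at least $v^2dt$.

Finally, the set $\{\chi=\pi,\chi'=0\}$ is invariant, so the geodesic can meet the plane
$\chi=\pi$ only transversally. Reflection in this plane is an isometry. If the geodesic
returned to the plane, reflecting its initial part would give a minimizing curve with a
corner, which is impossible. As it ends at $\chi=3\pi$, we must have $\chi'(0)>0$. The
other end is treated in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{drift}]
Let $J=\lceil10\pi Rv\rceil$ and $D=600R^2v$. Choose unit vectors $u_0,\dots,u_J$ with
$u_0=V^-/v$, $u_J=V^+/v$ and $|u_k-u_{k-1}|\le\pi/J$. Choose points $z_0,\dots,z_{J+1}$ of
the lattice $2\pi R_1\Z\times2\pi R_2\Z$ with $|z_{k+1}-z_k-Du_k|\le5R$, and set
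\[
W_k:=z_k+[-\pi R_1,\pi R_1]\times[-\pi R_2,\pi R_2].
\]
Then $g(z_k)=1$, $g\ge3$ on $\del W_k$, and $W_k$ lies within $5R$ of $z_k$. For any
$X_k\in W_k$ and $X_{k+1}\in W_{k+1}$,
\begin{equation}\label{direction}
|X_{k+1}-X_k-Du_k|\le15R,\qquad
\Big|\frac{X_{k+1}-X_k}{|X_{k+1}-X_k|}-u_k\Big|\le\frac{30R}D .
\end{equation}
In particular Lemma \ref{segment} applies to each such pair.

Fix $X_0=z_0$ and $X_{J+1}=z_{J+1}$, and minimize $\sum_{k=0}^J\rho(X_k,X_{k+1})$ over
the compact set $W_1\times\dots\times W_J$. We claim that the minimum is interior. Suppose
that $X_k\in\del W_k$, and replace $X_k$ by $z_k$. By \eqref{direction}, the gradient of
$X\mapsto v|X-X_{k-1}|+v|X_{k+1}-X|$ on $W_k$ has norm at most $v(\pi/J+60R/D)$. So this
function changes by at most $5Rv(\pi/J+60R/D)\le1$. Applying \eqref{length} four times,
the new sum minus the old one is at most
\[
1+4-8(\sqrt3-1)<0,
\]
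a contradiction.

Join the points $((2k+1)\pi,X_k)$, $k=0,\dots,J+1$, by minimizing geodesics. Each break
point can move freely in its plane $\chi=(2k+1)\pi$. By the first variation formula,
$\xi'$ is therefore continuous there. By \eqref{energy} so is $|\chi'|$, and by Lemma
\ref{segment} $\chi'>0$ on both sides. Hence the broken geodesic is a solution of
\eqref{model}. Each segment lasts at most $CD/v\le CR^2$, so the total duration is at most
$CR^3v\le CR^4$.

The first segment has $\cE\le19$ and duration at least $1$. So at some time on it
$\chi'^2+|\xi'-V|^2\le38$, where $|V-V^-|\le30Rv/D\le1$ by \eqref{direction}. We take this
time as the origin. The same argument on the last segment gives the time $T$.
\end{proof}

\section{Gear trains and unstable orbits}

The following lemma produces a heavy rotator out of a chain of angles with ratio two.

\begin{lemma}\label{gear}
Let $k_0,\dots,k_n$ be vectors in a Euclidean space with Gram matrix $G\ge\Id$. Then
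\begin{equation}\label{frame}
|X|^2\le\sum_a(k_a\cdot X)^2\qquad\text{for all $X$ in their span.}
\end{equation}
Let $w$ be the vector in their span such that $k_a\cdot w=2^{n-a}$ for $0\le a\le n$. Then
$2^n/|k_0|\le|w|\le2^{n+1}$, and
\begin{equation}\label{reaction}
\frac w{|w|^2}=k_n+\sum_{a=1}^n\lambda_a(k_{a-1}-2k_a)\qquad
\text{with }\ |\lambda_a|\le1+\frac1{|w|}.
\end{equation}
\end{lemma}

\begin{proof}
If $X=\sum c_ak_a$, then $|c|^2\le|X|^2=c\cdot Gc\le|Gc|^2$. This proves \eqref{frame},
and hence the upper bound on $|w|$. The lower bound follows from $k_0\cdot w=2^n$.

Write $w/|w|^2=\sum c_ak_a$, so that $|c|\le1/|w|$. Let $u=(2^{n-a})_{a=0}^n$, and let
$e_0,\dots,e_n$ be the standard basis of $\R^{n+1}$. Then $c\cdot u=1=e_n\cdot u$. The
vectors $e_{a-1}-2e_a$ form a basis of $u^\perp$, so
$c-e_n=\sum\lambda_a(e_{a-1}-2e_a)$ for some $\lambda\in\R^n$. The right hand side has
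norm at least $2|\lambda|-|\lambda|$. Thus $|\lambda|\le|c|+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{block}]
Fix $I_0$ for which Lemma \ref{subset} holds, and let $\tau$ and $B_i$ be as there.
Throughout, $m$ is large in terms of $q,s,\om_0,I_0$. Set
\[
n:=\lceil100sm^{3/2}\rceil,\qquad n_0:=0,\qquad n_1=n_2:=n,\qquad p:=\lceil\log^2m\rceil .
\]
We build three trains, indexed by $i=0,1,2$. Train $0$ will be the pendulum, and energy
will flow from train $2$ to train $1$.

\medskip\noindent\emph{Step 1: the resonances.}
Let $S_i:=\{j:(i+1)m^2\le-j<(i+2)m^2\}$. Since $(n+1)p\le m^2$, we can choose $n_i+1$
disjoint subsets of $S_i$ with $p$ elements each. On each of them, the $2^p$ subset sums
of the $\om_j$ lie in an interval of length $p\|\om\|_\infty$. So two of these sums differ
by at most $p\|\om\|_\infty/(2^p-1)\le\tau/m$. This gives non-zero vectors
$\beta_{i,a}\in\{-1,0,1\}^{S_i}$, $0\le a\le n_i$, with disjoint supports of size at most
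$p$ and with $|\om\cdot\beta_{i,a}|\le\tau/m$. Put
\[
\Omega_0:=0,\qquad\Omega_1:=\om\cdot\beta_{1,0},\qquad\Omega_2:=\tau/2 .
\]
We apply Lemma \ref{subset} with $t=2^{-a}\Omega_i-\om\cdot\beta_{i,a}$. It gives
$\nu_{i,a}\in\{-1,0,1\}^{B_i}$ such that $k_{i,a}:=\beta_{i,a}+\nu_{i,a}$ satisfies
\begin{equation}\label{resonant}
|\om\cdot k_{i,a}-2^{-a}\Omega_i|\le e^{-m/4}.
\end{equation}
We may and do take $\nu_{1,0}=0$. Note that
\begin{equation}\label{size}
|k_{i,a}|^2\le m+p\le2m,\qquad|k_{i,a}|_\star\le2m^{3/2}+2pm\le3m^{3/2}.
\end{equation}
Looking only at the sites in $S_0\cup S_1\cup S_2$, we see that
$|\sum c_{i,a}k_{i,a}|^2\ge\sum c_{i,a}^2$. So the Gram matrix of the whole family is at
least $\Id$. Different trains have disjoint supports, and are therefore orthogonal. Let
$w_i\in\R^{\Lambda_m}$ and $\lambda_{i,a}$ be given by Lemma \ref{gear} for the $i$-th
train. Then $|\lambda_{i,a}|\le2$ and, since $|w_0|=1/|k_{0,0}|$,
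\begin{equation}\label{masses}
\frac1{\sqrt{2m}}\le|w_0|\le1,\qquad
\frac{2^n}{\sqrt{2m}}\le|w_i|\le2^{n+1}\quad(i=1,2).
\end{equation}

\medskip\noindent\emph{Step 2: the potential.}
Introduce the angles $x_i:=k_{i,n_i}\cdot\theta$ and
$\psi_{i,a}:=(k_{i,a-1}-2k_{i,a})\cdot\theta$, and define
\begin{align*}
F(x)&:=2^{-n}(\cos x_0-1)(3-\cos x_1-\cos x_2),\\
f_m(\theta)&:=F(x)+\sum_{i=1}^2\del_{x_i}F(x)\sum_{a=1}^n\lambda_{i,a}\sin\psi_{i,a}.
\end{align*}
By \eqref{size}, every harmonic $\nu$ of $f_m$ has $|\nu|_\star\le15m^{3/2}$. Since
$100\log2>69$,
\[
\nn{f_m}_{4s}\le Cn\,2^{-n}e^{60sm^{3/2}}\le e^{-sm^{3/2}} .
\]
At a point where all the $\psi_{i,a}$ vanish, \eqref{reaction} gives
\begin{equation}\label{force}
\del_\theta f_m=\sum_{i=0}^2\del_{x_i}F(x)\,\frac{w_i}{|w_i|^2}.
\end{equation}
Write $\om=\om^\parallel+\om^\perp$ in $\R^{\Lambda_m}$, where $\om^\parallel$ is the
orthogonal projection on the span of all the $k_{i,a}$. Let $x(t)\in\R^3$ be any solution
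of
\begin{equation}\label{reduced}
|w_i|^2\,\ddot x_i=-\e\,\del_{x_i}F(x),\qquad i=0,1,2,
\end{equation}
and set
\[
\theta(t):=t\,\om^\perp+\sum_{i=0}^2x_i(t)\,w_i .
\]
Then $k_{i,a}\cdot\theta(t)=2^{n_i-a}x_i(t)$. So the notation $x_i$ is consistent, and all
the $\psi_{i,a}$ vanish identically. By \eqref{force}, $\theta(t)$ is an exact solution of
$\ddot\theta=-\e\,\del_\theta f_m$.

\medskip\noindent\emph{Step 3: the orbit.}
Let $h:=\sqrt{\e\,2^{-n}}$ and $R_i:=|w_i|/|w_0|$ for $i=1,2$. If $(\chi,\xi)$ solves
\eqref{model}, then
\[
x_0(t)=\chi(ht/|w_0|),\qquad x_i(t)=R_i^{-1}\xi_i(ht/|w_0|)
\]
solves \eqref{reduced}, and $|w_0|\dot x_0=h\chi'$, $|w_i|\dot x_i=h\xi_i'$. Choose
\[
V^-:=h^{-1}2^{-n}\big(|w_1|\Omega_1,\ |w_2|\Omega_2\big),\qquad v:=|V^-|,\qquad V^+:=(v,0).
\]
From \eqref{masses} and $1/m\le\e\le1$ we get
\[
\frac\tau{2\sqrt{2m}}\le hv\le1,\qquad
\frac{2^{-n/2}}{\sqrt m}\le h\le2^{-n/2},\qquad
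\frac{2^n}{\sqrt{2m}}\le R_i\le2^{n+1}\sqrt{2m}.
\]
Hence $1\le v\le\sigma\min\{R_1,R_2\}$ for large $m$. We take the solution given by Lemma
\ref{drift}. Its final time corresponds to
\[
t_m:=|w_0|T/h\le Cm^{5/2}2^{9n/2}\le2^{5n}\le e^{350sm^{3/2}} .
\]

At time $0$ we write
\[
\dot\theta(0)-\om=\sum_{i=0}^2\big(\dot x_i(0)-2^{-n_i}\Omega_i\big)w_i+X,\qquad
X:=\sum_{i=0}^22^{-n_i}\Omega_iw_i-\om^\parallel .
\]
Each term of the first sum has norm at most $8h$. Since
$k_{i,a}\cdot X=2^{-a}\Omega_i-\om\cdot k_{i,a}$, the bounds \eqref{frame} and
\eqref{resonant} give $|X|\le\sqrt{2n+3}\,e^{-m/4}$. Therefore
\[
\|\dot\theta(0)-\om\|_q\le(4m^2)^q\big(24h+\sqrt{2n+3}\,e^{-m/4}\big)\le e^{-m/5}.
\]

At time $t_m$ we use $k_{1,0}=\beta_{1,0}$ and \eqref{masses} to get
\[
\beta_{1,0}\cdot(\dot\theta(t_m)-\om)=2^n\dot x_1(t_m)-\Omega_1
\ge\frac{h(v-8)}2-\frac\tau m\ge\frac\tau{7\sqrt m}.
\]
The vector $\beta_{1,0}$ has at most $p$ non-zero entries, all equal to $\pm1$ and located
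at sites $|j|\ge m^2$. Since $q>1$, we conclude that
\[
\|\dot\theta(t_m)-\om\|_q\ge\frac{m^{2q}\,\tau}{7p\sqrt m}
=\frac{m^{q-1/2}}{7\cdot4^{q+1}p}\ge\sqrt m .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{instab}]
Fix $I_0\in\cC$ for which Theorem \ref{block} holds, say for $m\ge m_0$. Enlarge $m_0$ so
that $\sum_{m\ge m_0}e^{-sm^{3/2}}\le1$. Let $\pi_m$ be the projection on the harmonics
$\nu$ whose support meets $\Lambda_m$. For a number $0<r_m\le e^{-sm^{3/2}}$ set
\[
\mathscr O_m:=\{f\in\sF:\ \nn{\pi_m(f-f_m)}_{4s}<r_m\},
\]
which is open in $\sF$. For $f\in\mathscr O_m$ and $j\in\Lambda_m$ we have, on all of
$\T^\Z$,
\begin{equation}\label{near}
|\del_{\theta_j}f-\del_{\theta_j}f_m|\le Cr_m,\qquad
|\del_{\theta_j}f|\le Ce^{-sm^{3/2}} .
\end{equation}
Let $\theta^{(m)}$ be the solution in Theorem \ref{block}. By the first bound in
\eqref{near} and Gronwall's lemma on $[0,e^{350sm^{3/2}}]$, we can fix $r_m$,
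independently of $\e\in[1/m,1]$, so that the following holds. If $f\in\mathscr O_m$, every
orbit of \eqref{ham} whose initial angles and velocities on $\Lambda_m$ are those of
$\theta^{(m)}$ satisfies
\begin{equation}\label{far}
\|I(t_m)-I_0\|_q=\|\dot\theta(t_m)-\om\|_q\ge\sqrt m-1 .
\end{equation}

Now let $\e\in(0,\e_0)$, let $m\ge1/\e$ be large, and let $f\in\mathscr O_m$. We show that
one of these orbits starts close to $\sT$. The first equation in \eqref{inv} says that $A$
has zero mean. The second one, together with \eqref{near}, gives
$|\om\cdot\nu|\,|(A_\nu)_j|\le Ce^{-sm^{3/2}}$ for $j\in\Lambda_m$, because Fourier
coefficients are bounded by the supremum norm. We use this for
$|\nu|_\star\le K:=m^{5/4}$, and \eqref{small} for the other $\nu$. By Lemma \ref{count},
\[
\sup_\f\max_{j\in\Lambda_m}\jap j^q|A_j(\f)|
\le C(4m^2)^q\Big(\cN(K)\Gamma(K)e^{-sm^{3/2}}+e^{-sK}\Big)<e^{-m/5}.
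\]
Since $\Theta$ is onto, there is $\f$ such that $\theta(0):=\Theta(\f)$ agrees with
$\theta^{(m)}(0)$ on $\Lambda_m$. Let $I(0)$ be equal to $\dot\theta^{(m)}(0)-\om_0$ on
$\Lambda_m$, and to $I_0+A(\f)$ elsewhere. This point is at distance less than
$2e^{-m/5}$ from $\sT$. By \eqref{far} and \eqref{small}, its orbit is outside $\sU_1$ at
time $t_m\le e^{350sm^{3/2}}$.

For (i) take $f_*:=\sum_{m\ge m_0}f_m\in\sF$. The sets $\Lambda_m$ are disjoint, so
$f_*\in\mathscr O_m$ for all $m\ge m_0$. Given a small $\de$, let $m$ be the least power
of $4$ with $2e^{-m/5}\le\de$. Then $m\le21\log(1/\de)$, and (i) holds with
$\kappa_2=350\cdot21^{3/2}$.

For (ii) take $\mathscr G:=\bigcap_{m'\ge m_0}\bigcup_{m\ge m'}\mathscr O_m$. If $P$ is a
real trigonometric polynomial with $\nn P_{4s}<1$, then $P+f_m\in\mathscr O_m$ for large
$m$, and $P+f_m\to P$. Such polynomials are dense in $\sF$, so $\mathscr G$ is a dense
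$G_\delta$ by Baire's theorem. Each $f\in\mathscr G$ lies in infinitely many
$\mathscr O_m$, and we take $\de=2e^{-m/5}$ for these $m$.
\end{proof}

\appendix

\section{Measure estimates}\label{measure}

\begin{proof}[Proof of Lemma \ref{typical}]
Let $0<|\nu|_\star\le K$, and put $a_j:=\jap j^{-q}|(Q\nu)_j|$ and $a:=\sup_ja_j$. We
have $\om\cdot\nu=\om_0\cdot\nu+I_0\cdot Q\nu$. Integrating first in a single coordinate
of $I_0$ gives
\[
\meas\{I_0\in\cB:|\om\cdot\nu|<\zeta\}\le2\zeta/a\qquad(\zeta>0).
\]
To bound $a$ from below, choose $i$ with $\nu_i\ne0$. Then $\jap i\le K^2$, so
$\|Q^{-1}e_i\|_q\le CK^{2q}$. By the symmetry of $Q$,
\[
1\le|\nu_i|=|Q^{-1}e_i\cdot Q\nu|\le CK^{2q}\sum_ja_j .
\]
By \eqref{basic} we also have $\|Q\nu\|_q\le CK^{2q}$, that is
$a_j\le CK^{2q}\jap j^{-2q}$. Thus $a_j\le\sqrt{a\,a_j}\le C\sqrt a\,K^q\jap j^{-q}$.
Summing over $j$ we find $a\ge C^{-1}K^{-6q}$. By Lemma \ref{count},
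\[
\meas\{I_0\in\cB:\Gamma(K)>e^{2\kappa_0K^{2/3}}\}\le CK^{6q}e^{-\kappa_0K^{2/3}},
\]
and the Borel--Cantelli lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{subset}]
Fix $i$ and put $\zeta=e^{-m/4}$. Give the entries of $\nu\in\{-1,0,1\}^{B_i}$ independent
values $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. The characteristic function
of $\om\cdot\nu$ is then
\[
\Phi(u)=\prod_{j\in B_i}\cos^2(u\om_j/2)\ge0 .
\]
With $\sinc x=\sin x/x$, Fourier inversion shows that the mean over $\nu$ of
$(1-|\om\cdot\nu-t|/\zeta)_+$ equals $\zeta/2\pi$ times
\begin{equation}\label{integral}
\int_\R\sinc^2(\zeta u/2)\,\Phi(u)\cos(ut)\,du .
\end{equation}
It suffices to show that \eqref{integral} is positive for all $|t|\le\tau$.

As functions of $I_0$, the $\om_j$ with $j\in B_i$ are independent, and uniform on
intervals of length at least $(4m)^{-q}=4\tau$. For $|u|\ge1/\tau$ the mean of
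$\cos(u\om_j)$ is therefore at most $2/(4\tau|u|)\le\frac12$, and the mean of $\Phi(u)$ is
at most $(3/4)^m$. Hence
\[
Z_m:=\int_{|u|\ge1/\tau}\sinc^2(\zeta u/2)\,\Phi(u)\,du
\]
has mean at most $2\pi\zeta^{-1}(3/4)^m\le2\pi e^{-3m/100}$. By Markov's inequality and
the Borel--Cantelli lemma, for almost every $I_0$ we have $Z_m\le e^{-m/100}$ for all
large $m$. Note that $Z_m$ does not depend on $t$.

For $|u|\le1/\tau$ and $|t|\le\tau$ we have $\cos(ut)\ge\frac12$, so the integrand in
\eqref{integral} is non-negative. On the smaller interval
$|u|\le u_0:=(m(1+\|\om\|_\infty))^{-1}$ we also have $\Phi\ge\frac34$ and
$\sinc^2(\zeta u/2)\ge\frac12$, so the integrand is at least $\frac16$. Thus
\eqref{integral} is at least $u_0/3-e^{-m/100}$, which is positive for large $m$.
\end{proof}

\end{document}
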